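\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_l}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\hf}{\tfrac12}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
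\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The generalized Tate conjecture for abelian threefolds and fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Grothendieck's generalized Tate conjecture for all abelian threefolds over finitely generated fields of characteristic $p$. We also prove it for all non-simple abelian fourfolds, and for simple fourfolds outside an explicit list which contains only one non-ordinary family. Some of the required cycles do not lift to characteristic zero. We construct them by moving theta divisors and curves along isogeny leaves. The remaining constituents of the cohomology are treated by comparing their monodromy with their Frobenius slopes.
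\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over a finitely generated field $L$ of characteristic $p>0$, and fix a prime $l\neq p$. The group $H^n(A)=H^n_{\text{\'et}}(A_{\ol L},\Ql)$ carries two decreasing filtrations. The \textbf{coniveau filtration} $N^rH^n(A)$ consists of the classes which vanish outside a closed subset of codimension at least $r$. To define the second filtration, spread $A$ out over a smooth connected $\bF_p$-variety $X$ with function field $L$. Let $F^rH^n(A)$ be the largest Galois submodule with the following property: for all closed points $x$ of some dense open subset of $X$, each eigenvalue of the geometric Frobenius at $x$ is $q_x^r$ times an algebraic integer. Here $q_x$ is the size of the residue field.

One always has $N^r\subseteq F^r$. Grothendieck's \textbf{generalized Tate conjecture} \cite[\S10.3]{Gro} asserts that
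$$N^rH^n(A)=F^rH^n(A)\qquad\text{for all }n\text{ and }r.$$
Our main result is the following; see \S\ref{sub:known} for the terminology.

\begin{theorem}\label{thm:A}
The generalized Tate conjecture holds for every abelian threefold over $L$. It holds for every abelian fourfold $A$ over $L$, except possibly when $A$ is simple and non-CM, and either
\begin{enumerate}[label=(\alph*)]
\item $A$ is ordinary, and is of type IV or of Mumford type; or
\item $A$ has Newton polygon $\{0,(\frac13)^3,(\frac23)^3,1\}$, and $\End^0(A_{\ol L})$ is an imaginary quadratic field acting with signature $(1,3)$.
\end{enumerate}
\end{theorem}

We do not settle cases (a) and (b). For $n=2r$ the conjecture is equivalent to the usual Tate conjecture, so the new content lies in $(n,r)=(3,1)$ and $(4,1)$.

\subsection*{Prior work on the generalized Tate and Hodge conjectures}
Over a finite field, Honda--Tate theory realizes every effective Frobenius eigenvalue in the cohomology of an abelian variety. Milne and Ramachandran used this to deduce the generalized Tate conjecture from the usual one \cite[Theorem 1.10]{MR}. The Hodge conjecture for CM abelian varieties \cite{OAI} makes their result unconditional for abelian varieties over finite fields; see \cite[3.3]{Mil}. Cycles on supersingular abelian varieties had been studied earlier by Suwa \cite{Suw}, Fakhruddin \cite{Fak} and Gordon--Joshi \cite{GJ}.

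Over function fields, the Tate conjecture for divisors on abelian varieties is due to Zarhin and Mori. For abelian fourfolds the full Tate conjecture was recently completed by Broe and Jiang \cite{BJ}, who also determine the monodromy groups in dimension at most four. We use both of their results. However, no analogue of Honda--Tate theory is known over a function field. Thus the usual conjecture does not formally give the generalized one: the variety which is to support a given piece of cohomology must still be found.

Over $\bC$, Hazama \cite{Haz} and Abdulali \cite{Abd} proved many cases of the generalized Hodge conjecture by realizing Hodge substructures in lower tensor powers of $H^1$; see also \cite{Via}. Schoen \cite{Sch} used Weil classes on a product with an elliptic curve for the same purpose. We borrow both devices in \S\ref{sub:lower}.

\subsection{Coniveau from isogeny leaves}
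The geometric part of the proof is the following statement.

\begin{theorem}\label{thm:B}
Let $A$ be an abelian variety of dimension at most four over an algebraically closed field of characteristic $p$, and let $n\geq3$. If every Newton slope of $H^n(A)$ is at least $1$, then $N^1H^n(A)=H^n(A)$.
\end{theorem}

When $n\leq\dim A$, the hypothesis forces the isogeny class of $A$ to contain positive dimensional families of principally polarized abelian varieties. For $n=\dim A$ we use a family over $\bP^1$ of the kind introduced by Moret-Bailly \cite{MB}. Its theta divisors sweep out $A$, and their middle cohomology has coniveau one modulo classes from $A$, by a theorem of Izadi and van Straten \cite{IvS}. For $H^3$ of a fourfold, we intersect a two-dimensional isogeny leaf with the Torelli locus, and study the Abel--Jacobi map of the resulting family of curves.

Since $N^1H^3$ is spanned by images of groups $H^1(Y)(-1)$, Theorem~\ref{thm:A} produces intermediate Jacobians.

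\begin{corollary}\label{cor:J}
Let $A$ be covered by Theorem~\ref{thm:A}. Over a finite extension of $L$, there is an abelian variety $J$ such that $F^1H^3(A)(1)$ is a quotient of $H^1(J)$.
\end{corollary}

\subsection{Examples}

\begin{example}[Cycles which do not lift]
Let $A$ be the generic principally polarized threefold of $p$-rank one. Its monodromy group is $\GSp_6$, so the primitive cohomology $P\subseteq H^3(A)$ is irreducible of dimension $14$. The slopes of $P$ lie in $[1,2]$, and Theorem~\ref{thm:B} shows that $P$ is supported on a divisor. On a polarized lift to characteristic zero, $P$ contains $H^{3,0}$ and has no such support. The monodromy representation of the abelian variety $J$ of Corollary~\ref{cor:J} contains $P(1)$, and is therefore not minuscule. For other non-minuscule examples see \cite{Bul}.
\end{example}

\begin{example}[The excluded non-ordinary family]
In case (b) we have $H^1(A)=U\oplus U'$, with slopes $\{0,(\frac13)^3\}$ and $\{(\frac23)^3,1\}$. The $20$-dimensional constituent of $\bigwedge^2U\otimes U'$ lies in $F^1H^3(A)$, although $H^3(A)$ has a slope $\frac23$. Our constructions do not reach this constituent.
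\end{example}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:slopes} reduces Theorem~\ref{thm:A} to a statement about one Frobenius element. Theorem~\ref{thm:B} is proved in Section~\ref{sec:leaves}. Section~\ref{sec:simple} deals with simple fourfolds, and Section~\ref{sec:nonsimple} with threefolds and non-simple fourfolds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Coniveau}\label{sub:coniveau}
Let $Z$ be smooth and projective over an algebraically closed field. By de Jong's alterations and the theory of weights \cite{Del}, $N^rH^n(Z)$ is the sum of the images of the maps
$$H^{n-2r}(Y)(-r)\longrightarrow H^n(Z)$$
induced by algebraic correspondences, with $Y$ smooth and projective. In particular, coniveau is compatible with correspondences, and $N^1H^\bullet(Z)$ is an ideal. The filtration is unchanged by an extension of algebraically closed fields.

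\begin{lemma}\label{lm:sp}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field of characteristic $p$. Let $\ol\eta$ be the spectrum of an algebraic closure of its fraction field, and let $\ol R$ be the integral closure of $R$ in that field. If $U$ is smooth of finite type over $R$, then a class in $H^n(U_{\ol R})$ which vanishes on $U_{\ol\eta}$ also vanishes on the special fiber.
\end{lemma}

\begin{proof}
For $j:\ol\eta\to\Spec\ol R$ we have $Rj_*\bZ/l^m=\bZ/l^m$. By smooth base change, $H^n(U_{\ol R})\to H^n(U_{\ol\eta})$ is an isomorphism.
\end{proof}

Applying this to the complement of the closure of a divisor, we see that $N^1$ can only grow under specialization in a smooth projective family.

\subsection{The Tate conjecture and monodromy}\label{sub:known}
In proving Theorem~\ref{thm:A} we are free to apply isogenies and to enlarge $L$. The words \textbf{simple} and \textbf{CM}, and the Albert types I--IV, refer to $A_{\ol L}$. We assume that $A$ is a product of simple factors, that all its endomorphisms are defined over $L$, and that the Zariski closure $G$ of the Galois image on $V=H^1(A)$ is connected. The group $G$ is reductive, by Zarhin and Mori. A \textbf{constituent} of a $G$-module is an irreducible submodule.

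A fourfold is of \textbf{Mumford type} if $G^{\der}$ acts on $V$ through the tensor product of the standard representations of $\SL_2^3$. If an imaginary quadratic field in which $p$ splits acts on $A$, the \textbf{signature} is the pair of dimensions of the two resulting factors of $A[p^\infty]$.

\begin{theorem}[\cite{OAI}, \cite{MR}; see {\cite[3.3]{Mil}}]\label{thm:CM}
The generalized Tate conjecture holds for abelian varieties over finite fields.
\end{theorem}

If $A$ is simple, then $V=\bigoplus_\sigma U_\sigma^{\oplus m}$, where $\sigma$ runs over the embeddings of the center of $\End^0(A)$, and each $U_\sigma$ is cut out by a primitive idempotent of $\End^0(A)\otimes\Ql$. When the center is imaginary quadratic and $m=1$, we write $V=U\oplus U'$.

\begin{theorem}[{\cite[Theorems 1.1, 1.8, 5.5 and 9.4, \S8, \S9.3]{BJ}}]\label{thm:BJ}
Suppose that $\dim A\leq4$. Then the Tate conjecture holds for $A$, and $G^{\der}$ is the product of the derived monodromy groups of the non-isogenous simple factors of $A$. If $A$ is simple and non-CM, then the following hold.
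\begin{enumerate}
\item If $A$ is of type I or II and not of Mumford type, then $G^{\der}=\prod_\sigma\Sp(U_\sigma)$.
\item If $A$ is of type III, then $\dim A=4$, $V=U^{\oplus2}$ and $G^{\der}=\SO(U)$.
\item If $A$ is of type IV and $\dim A\leq3$, then $\dim A=3$, $\End^0(A)$ is imaginary quadratic, and $G^{\der}=\SL(U)$.
\item If $A$ is a non-ordinary fourfold of type IV, then its $p$-rank is at most $2$. Either $\End^0(A)$ is imaginary quadratic and $G^{\der}=\SL(U)$, or $\End^0(A)$ is a quartic CM field and $G^{\der}=\SL_2^2$. In the latter case the Newton polygon is $\{0^2,(\hf)^4,1^2\}$ or $\{(\frac14)^4,(\frac34)^4\}$.
\end{enumerate}
\end{theorem}

\subsection{Newton strata and isogeny leaves}
The least slope of $H^n(A)$ is the sum of the $n$ least slopes of $A$. For a threefold, the least slope of $H^3$ is at least $1$ exactly when the $p$-rank is at most $1$. For fourfolds the values are as follows.

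\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ccc}
\toprule
Newton polygon & least slope of $H^3$ & least slope of $H^4$\\
\midrule
$\{0^4,1^4\}$ & $0$ & $0$\\
$\{0^3,(\hf)^2,1^3\}$ & $0$ & $1/2$\\
$\{0^2,(\hf)^4,1^2\}$ & $1/2$ & $1$\\
$\{0,(\frac13)^3,(\frac23)^3,1\}$ & $2/3$ & $1$\\
$\{(\frac14)^4,(\frac34)^4\}$ & $3/4$ & $1$\\
$\{0,(\hf)^6,1\}$ & $1$ & $3/2$\\
$\{(\frac13)^3,(\hf)^2,(\frac23)^3\}$ & $1$ & $3/2$\\
$\{(\hf)^8\}$ & $3/2$ & $2$\\
\bottomrule
\end{tabular}
\end{center}

Let $\cA_g$ be the moduli space of principally polarized abelian varieties, with an auxiliary level structure when needed. Let $W_\xi\subseteq\cA_{g,\ol\bF_p}$ be the stratum with Newton polygon $\xi$.

\begin{theorem}\label{thm:strata}
\begin{enumerate}
\item The closure of $W_\xi$ consists of all points whose Newton polygon lies on or above $\xi$ \cite{Oo01}.
\item If $\xi$ is not supersingular, the monodromy group at a generic point of $W_\xi$ is $\GSp_{2g}$ \cite{Cha,CO}.
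\item For $\xi=\{0,(\hf)^6,1\}$, the isogeny leaf through a geometric point $A$ of $W_\xi$ is proper of dimension two, and all its geometric points are isogenous to $A$ \cite[\S4 and 8.1]{Oo04}.
\end{enumerate}
\end{theorem}

\section{Slopes of constituents}\label{sec:slopes}

Throughout this section $\dim A\leq4$. Put
$$Q^n(A)=H^n(A)/N^1H^n(A).$$
This $G$-module vanishes for $n>\dim A$, and $Q^n(A_1\times A_2)$ is a quotient of $\bigoplus_{i+j=n}Q^i(A_1)\otimes Q^j(A_2)$.

\subsection{Good points}
Call a closed point $x\in X$ \textbf{good} if
\begin{itemize}
\item the powers of Frobenius at $x$ are Zariski dense in a maximal torus of $G$;
\item each simple factor of $A$ has its generic Newton polygon at $x$;
\item the Frobenius eigenvalues on $N^1H^\bullet(A)$ are divisible by $q=q_x$.
\end{itemize}
The last two conditions hold on a dense open subset. By Serre's theory of Frobenius tori (see \cite[Theorem 1.2.2]{DAd}), every dense open subset of $X$ contains a good point. A good point for $A$ is good for each factor of $A$.

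Fix a good point $x$. By a \textbf{place} we mean a $p$-adic valuation $v$ of $\ol\bQ\subseteq\Ql$ with $v(q)=1$. The \textbf{slopes} of a $G$-module $M$ at $v$ are the valuations of its Frobenius eigenvalues. Let $\mu(M)$ be the least slope of $M$ over all places. We call $M$ \textbf{effective} if $\mu(M)\geq1$. If $M$ has weight $n$, then passing to the complex conjugate place $\ol v$ replaces each slope $s$ by $n-s$. We call $M$ \textbf{self-dual} if $M\cong M^\vee(-n)$. A self-dual module has the same slopes at $v$ and $\ol v$.

Two modules are \textbf{conjugate} if an element of $\Gal(\ol\bQ/\bQ)$ carries the eigenvalues of one to those of the other. Conjugate modules have the same $\mu$. If $A$ is simple, the characteristic polynomial of Frobenius over the center of $\End^0(A)$ has coefficients in that center. Hence $\Gal(\ol\bQ/\bQ)$ permutes the multisets of eigenvalues of the $U_\sigma$ in the same way as it permutes the embeddings $\sigma$.

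\begin{defn}
We say that $A$ has \textbf{property (P)} if, at every good point and for every $n$, no constituent of $Q^n(A)$ is effective.
\end{defn}

\begin{lemma}\label{lm:kron}
\begin{enumerate}
\item A submodule $M\subseteq H^{2r}(A)$ with $\mu(M)\geq r$ consists of Tate classes.
\item A rank one lisse sheaf on $X$, whose eigenvalue at $x$ is a Weil number of weight $2r$ and has slope $r$ at every place, becomes $\Ql(-r)$ over a finite extension of $L$.
\item Every root of $G$ has nonzero slope at some place.
\end{enumerate}
\end{lemma}

\begin{proof}
By Kronecker's theorem, a Weil number of weight zero whose slopes are all nonnegative is a root of unity. A character of the maximal torus whose value on Frobenius is a root of unity is trivial. This proves (3). It also proves (1), since a representation of $G$ on which a maximal torus acts trivially is trivial. For (2), use in addition that a rank one sheaf is the product of a character of finite order and a character of the Galois group of $\bF_p$ \cite[1.3.4]{Del}.
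\end{proof}

By (1) and the Tate conjecture for divisors, the condition in (P) always holds for $n\leq2$. It also holds for all $n$ when $A$ is CM, by Theorem~\ref{thm:CM}, since $A$ is then isogenous to a variety defined over a finite field.

\begin{lemma}\label{lm:P}
Property (P) implies the generalized Tate conjecture for $A$.
\end{lemma}

\begin{proof}
By hard Lefschetz we may assume that $n\leq\dim A$. The case $r=0$ is trivial, and $F^r=0$ for $2r>n$. Choose a good point in the open subset occurring in the definition of $F^r$. If $n=2r$, use Lemma~\ref{lm:kron}(1) and Theorem~\ref{thm:BJ}. Otherwise $r=1$. The image of $F^1H^n(A)$ in $Q^n(A)$ is then effective, hence zero.
\end{proof}

The next lemma is the main way in which we use Theorem~\ref{thm:B}, whose proof is independent of this section.

\begin{lemma}\label{lm:conj}
Let $n\geq3$. If the constituents of $Q^n(A)$ are conjugate to one another, then none of them is effective.
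\end{lemma}

\begin{proof}
If one is effective, then all are. Since $N^1H^n(A)$ is effective, every Newton slope of $H^n(A)$ is then at least $1$. So $Q^n(A)=0$ by Theorem~\ref{thm:B}.
\end{proof}

\subsection{Constituents coming from lower degree}\label{sub:lower}
The space $V^{\otimes m}$ is cut out of $H^m(A^m)$ by an algebraic projector. Therefore, if a map $V^{\otimes(n-2)}(-1)\to H^n(A)$ is a $\Ql$-linear combination of algebraic correspondences, its image lies in $N^1$. This applies to all maps built from endomorphisms, the polarization and permutations of factors.

\begin{lemma}\label{lm:weil}
Let $U\subseteq V$ be a four-dimensional subspace such that $\bigwedge^4U$ is spanned by a Tate class over some finite extension of $L$. Then $\bigwedge^3U\subseteq N^1H^3(A)$.
\end{lemma}

\begin{proof}
The class is algebraic by Theorem~\ref{thm:BJ}. Pull it back by the addition map $A\times A\to A$ and take the K\"unneth component in $H^1\otimes H^3$. Through the polarization, this component defines an algebraic map $V(-1)\to H^3(A)$ with image $\bigwedge^3U$.
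\end{proof}

\begin{lemma}\label{lm:sympl}
Let $A$ be a power of a simple non-CM abelian variety as in Theorem~\ref{thm:BJ}(1), and put $g=\dim A$. Every constituent of $Q^\bullet(A)$ is self-dual. The constituents of $Q^g(A)$ are isomorphic to one another, and have the same slopes at all places. The constituents of $Q^{g-1}(A)$ are conjugate to one another.
\end{lemma}

\begin{proof}
Write $V=\bigoplus_\sigma U_\sigma^{\oplus m}$, with $e$ embeddings $\sigma$ and $\dim U_\sigma=2h$, so that $g=ehm$. By Cauchy's formula, $\bigwedge^nV$ is a sum of modules $\bigotimes_\sigma S_{\lambda_\sigma}U_\sigma$, where the partitions $\lambda_\sigma$ have at most $m$ columns and $\sum|\lambda_\sigma|=n$. By Weyl's construction, $S_\lambda U_\sigma$ is the sum of its traceless part and of images of $U_\sigma^{\otimes(|\lambda|-2)}(-1)$ under insertions of the symplectic form. The latter contribute only to $N^1$. The traceless part is irreducible and self-dual if $\lambda$ has at most $h$ rows, and is zero otherwise.

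Thus for a constituent of $Q^n(A)$, each $\lambda_\sigma$ fits in an $h\times m$ rectangle. If $n=g$, all the rectangles are full. If $n=g-1$, the corner box is missing from exactly one of them. The lemma follows because $\Gal(\ol\bQ/\bQ)$ permutes the $\sigma$ transitively.
\end{proof}

\section{Coniveau from isogeny leaves}\label{sec:leaves}

In this section we prove Theorem~\ref{thm:B}. We may assume that $A$ is principally polarized and that $n\leq g=\dim A$. By the table in Section~\ref{sec:prelim}, its Newton polygon lies on or above
$$\xi=\{0,(\hf)^4,1\},\qquad\{0^2,(\hf)^4,1^2\},\qquad\{0,(\hf)^6,1\}$$
in the cases $(g,n)=(3,3)$, $(4,4)$, $(4,3)$ respectively. By Theorem~\ref{thm:strata}(1) and specialization, it suffices to treat a geometric generic point of $W_\xi$. From now on $A$ is such a point, over the algebraic closure $k$ of a finitely generated field.

Let $\theta$ be the class of the polarization. The decomposition
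$$H^n(A)=P\oplus\theta H^{n-2}(A)$$
is orthogonal for the pairing $\int\alpha\beta\,\theta^{g-n}$, and the second summand lies in $N^1$. The primitive part $P$ is an irreducible Galois module by Theorem~\ref{thm:strata}(2), and $N^1$ is Galois stable. Hence
\begin{equation}\label{eq:enough}
\text{if }N^1H^n(A)\text{ is not orthogonal to }P,\text{ then }N^1H^n(A)=H^n(A).
\end{equation}

\subsection{Theta divisors}
Let $(B,\Theta)$ be a very general complex principally polarized abelian variety of dimension $g\in\{3,4\}$. Then $\Theta$ is smooth, and
\begin{equation}\label{eq:IvS}
H^{g-1}(\Theta)=H^{g-1}(B)+N^1H^{g-1}(\Theta).
\end{equation}
For $g=3$, the divisor $\Theta$ is the symmetric square of a curve, so $H^2(\Theta)$ is spanned by $H^2(B)$ and a divisor class. For $g=4$, hard Lefschetz gives $H^3(\Theta)=H^3(B)\oplus\ker(H^3(\Theta)\to H^5(B))$. Izadi and van Straten proved that this kernel lies in the image of the Abel--Jacobi map of a family of curves in $\Theta$, and hence in $N^1$ (\cite{IvS}; see also the introduction of \cite{ITW}).

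We need a form of \eqref{eq:IvS} in characteristic $p$ which allows singularities.

\begin{lemma}\label{lm:theta}
Let $(B,\Theta)$ be any principally polarized abelian variety of dimension $g\in\{3,4\}$ over an algebraically closed field $\kappa$ of characteristic $p$. There is a dense open subset $U\subseteq\Theta$ such that $H^{g-1}(\Theta)$ and $H^{g-1}(B)$ have the same image in $H^{g-1}(U)$.
\end{lemma}

\begin{proof}
The divisor $\Theta$ is reduced. Indeed, if $\Theta\geq2D$ with $D>0$, then $\Theta-2D+D_a+D_{-a}$ would move in $|\Theta|$ as $a$ varies in $B$.

Since $\cA_g$ is smooth, we can lift $B$ with its polarization to $R=W(\kappa)$. We choose the lift outside the countably many hypersurfaces of $\cA_g$ defined over $\bQ$. Then \eqref{eq:IvS} holds on its geometric generic fiber. The line bundles inducing the polarization form a torsor under the dual abelian scheme, so $\mathcal O(\Theta)$ lifts. Its section lifts because $H^1(B,\mathcal O(\Theta))=0$. We obtain a flat family $\Theta_R$.

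After a finite extension of $R$, choose a divisor $Z$ in the generic fiber of $\Theta_R$ which supports $N^1H^{g-1}$. Let $U_R$ be the smooth locus of $\Theta_R/R$ with the closure of $Z$ removed. Its special fiber $U$ is dense in $\Theta$. By proper base change, any $\alpha\in H^{g-1}(\Theta)$ extends to $\Theta_{\ol R}$. By \eqref{eq:IvS}, there is a class $\beta\in H^{g-1}(B_{\ol R})=H^{g-1}(B)$ such that $\alpha-\beta$ vanishes on $U_{\ol\eta}$. Then $\alpha-\beta$ vanishes on $U$ by Lemma~\ref{lm:sp}.
\end{proof}

\subsection{The middle degree}
Let $n=g$, so that $A$ has $p$-rank $g-2$. The following construction is due to Moret-Bailly \cite{MB} for surfaces.

\begin{lemma}\label{lm:MB}
There are an isogeny $A'\to A$ and a divisor $\cD\subseteq A'\times\bP^1$, flat over $\bP^1$, with the following properties.
\begin{enumerate}
\item The projection $f:\cD\to A'$ is surjective.
\item The geometric generic fiber $D$ of $\pi:\cD\to\bP^1$ is the preimage of a principal theta divisor under a purely inseparable isogeny.
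\end{enumerate}
\end{lemma}

\begin{proof}
The local-local part of $A[p^\infty]$ is supersingular of height four, with a principal quasi-polarization. Such a group is the quotient of a superspecial group by $\alpha_p$, in such a way that the induced quasi-polarization has kernel $\alpha_p^2$ \cite{MB,LO}. This gives an isogeny $A'\to A$ and an ample line bundle $\mathcal L$ on $A'$ with $K(\mathcal L)\cong\alpha_p^2$ and $h^0(\mathcal L)=p$.

The subgroups $\alpha_p\subseteq K(\mathcal L)$ are parametrized by a projective line. Let $H$ be the generic one, defined over $k(t)$, and let $\kappa$ be an algebraic closure of $k(t)$. Since $H$ has prime order, the theta group of $\mathcal L_\kappa$ splits over $H$ \cite[\S23]{Mum}. The splitting is unique because $\Hom(\alpha_p,\mathbb G_m)=0$. So $\mathcal L_\kappa$ descends uniquely to $A'_\kappa/H$, where it defines a principal polarization. Let $D\in|\mathcal L|(\kappa)$ be the preimage of the theta divisor. By uniqueness, $D$ is fixed by $\operatorname{Aut}(\kappa/k(t))$, and is therefore defined over some $k(t^{1/p^e})$. This is again a rational function field. We get a morphism $\bP^1\to|\mathcal L|$, and hence a flat family $\cD$ satisfying (2).

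Suppose that this morphism is constant. Then the stabilizer of $D$ in $K(\mathcal L)$ is defined over $k$ and contains $H$, so it is all of $K(\mathcal L)$. The theta group then preserves a line in $H^0(\mathcal L)$. This is impossible, since $H^0(\mathcal L)$ is irreducible of dimension $p$. So the image of $\bP^1$ is a curve, and it meets every hyperplane of $|\mathcal L|$. This gives (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B} for $n=g$]
Identify $H^g(A)$ with $H^g(A')$. Suppose first that the restriction $P\to H^g(D)$ is nonzero. Let $\widetilde D\to D$ be surjective, with $\widetilde D$ smooth and projective of dimension $g-1$. The kernel of $H^g(D)\to H^g(\widetilde D)$ has weights less than $g$, so $P\to H^g(\widetilde D)$ is nonzero. By duality, the Gysin image of $H^{g-2}(\widetilde D)(-1)$ is not orthogonal to $P$. We conclude by \eqref{eq:enough}.

Now suppose that $P$ restricts to zero on $D$. A purely inseparable isogeny does not change \'etale cohomology, so Lemma~\ref{lm:theta} applies to $D\subseteq A'_\kappa$. Spreading out, we find a dense affine open subset $I\subseteq\bP^1$ and a dense open subset $\cU\subseteq\cD_I$, with projection $\pi':\cU\to I$, such that
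\begin{itemize}
\item the sheaves $R^j\pi_*\Ql$ and $R^j\pi'_*\Ql$ are lisse on $I$ and commute with base change;
\item the image of $R^{g-1}\pi_*\Ql\to R^{g-1}\pi'_*\Ql$ equals the image of the constant sheaf $H^{g-1}(A')$.
\end{itemize}
This image is therefore constant. Its fiber $M$ is a quotient of $H^{g-1}(A')$.

Since $I$ is an affine curve, the Leray spectral sequence gives an exact sequence
$$0\to H^1(I,R^{g-1}\pi_*\Ql)\to H^g(\cD_I)\to H^0(I,R^g\pi_*\Ql)\to0,$$
and a compatible sequence for $\cU$. By assumption $f^*P$ lies in the first term. Hence $P\to H^g(\cU)$ factors through a map
$$P\longrightarrow H^1(I)\otimes M.$$
All these objects descend to a finitely generated field, and the map is Galois equivariant. As $I$ is open in $\bP^1$, the group $H^1(I)$ is pure of weight $2$. So the target has weight $g+1$, while $P$ has weight $g$. The map is therefore zero, and $P$ vanishes on $\cU$.

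Finally, let $\cD_0$ be a reduced irreducible component of $\cD$ which dominates $A'$. It has dimension $g$. So there is a dense open subset $A^\circ\subseteq A'$ over which $\cD_0$ is finite, flat and contained in $\cU$. The trace map shows that $P$ vanishes on $A^\circ$. Thus $P\subseteq N^1$.
\end{proof}

\subsection{The third cohomology of a fourfold}
Let $(g,n)=(4,3)$.

\begin{lemma}\label{lm:curves}
There are a smooth connected projective curve $T$ over $k$, a non-isotrivial smooth projective family $\pi:\cC\to T$ of curves of genus four, and an isogeny $u:\Jac(\cC/T)\to A\times T$.
\end{lemma}

\begin{proof}
Over $\bC$, the closed Torelli locus in $\cA_4$ is the zero set of Schottky's modular form \cite{Igu}. Normalize this form to have coprime integral Fourier coefficients. By the $q$-expansion principle its divisor on $\cA_{4,\bZ}$ has no vertical component. The support of the divisor is thus the closure of the Torelli locus in characteristic zero, which is the image of the proper Torelli morphism on curves of compact type over $\bZ$. So in characteristic $p$ as well, the closed Torelli locus is the zero set of a section of an ample line bundle.

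By Theorem~\ref{thm:strata}(3), this locus contains a complete curve in the isogeny leaf of $A$. Since $A$ is simple, every point of the curve is the Jacobian of a smooth curve. On a smooth finite cover $T$ we obtain the family $\cC$ and an isogeny over the generic point. The isogeny extends over $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B} for $(g,n)=(4,3)$]
Put $V=H^1(A)$. Define $\phi:\cC\to A$ by $\phi(c)=u(6c-K_{C_t})$ for $c$ in the fiber $C_t$. Then $\phi^*:V\to H^1(C_t)$ is an isomorphism. Consider
$$\tau_\phi=\pi_*\phi^*:H^3(A)\longrightarrow H^1(T)(-1).$$
Compose its transpose with the inverse Lefschetz isomorphism $H^5(A)(1)\to H^3(A)$, which is algebraic on an abelian variety. The image of the composite lies in $N^1H^3(A)$. So by \eqref{eq:enough} it suffices to show that $\tau_\phi(P)\neq0$. Suppose, for a contradiction, that $\tau_\phi(P)=0$.

We first arrange that $\tau_\phi=0$ on all of $H^3(A)$. The monodromy group is $\GSp_8$, so $\phi_*[C_t]$ is a positive rational multiple of $\theta^3$. Let $\gamma:\bigwedge^3V\to V(-1)$ be contraction with the form $\int_{C_t}\phi^*(v_1v_2)$. Then $\gamma(P)=0$, and $\gamma(\theta v)=cv$ for some $c\in\bQ^\times$. For a morphism $s:T\to A$ we have $(\phi+s\pi)^*v=\phi^*v+\pi^*s^*v$. Expanding triple products gives
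$$\tau_{m\phi+s\pi}=m^3\tau_\phi+m^2s^*\circ\gamma\qquad(m\in\bZ).$$
The map $V\to H^1(T)$, $v\mapsto\tau_\phi(\theta v)$, is induced by an algebraic correspondence, and hence by an element of $\Hom(\Jac T,A)\otimes\bQ$. For sufficiently divisible $m>0$ we can therefore choose $s$ with $s^*v=-mc^{-1}\tau_\phi(\theta v)$. Replace $\phi$ by $m\phi+s\pi$. Now $\tau_\phi=0$, and $\phi^*:V\to H^1(C_t)$ is still an isomorphism.

Let $\alpha,\beta\in H^2(A)$ be primitive. The class $\phi^*\alpha$ has degree zero on the fibers of $\pi$, and $R^1\pi_*\Ql$ is the constant sheaf $V$. By the Leray spectral sequence,
$$\phi^*\alpha\in\pi^*H^1(T)\cup\phi^*V+\pi^*H^2(T).$$
The class $\phi^*\beta$ is orthogonal to the first summand because $\tau_\phi=0$. It is orthogonal to the second because it has degree zero on the fibers. Hence $\int_\cC\phi^*(\alpha\beta)=0$. On the other hand $\phi_*[\cC]$ is a multiple of $\theta^2$, again by monodromy, and $\int\alpha\beta\,\theta^2$ is nondegenerate on primitive classes. It follows that $\phi_*[\cC]=0$, so $\phi(\cC)$ is a curve.

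Let $Y$ be the normalization of this curve. Every $C_t$ maps onto $Y$, with degree independent of $t$. The map $H^1(Y)\to H^1(C_t)$ is surjective, so $Y$ has genus four. By Hurwitz's formula $C_t\to Y$ is purely inseparable. Thus $C_t^{(p^e)}\cong Y$ for a fixed $e$ and all $t$. This contradicts Lemma~\ref{lm:curves}, and completes the proof of Theorem~\ref{thm:B}.
\end{proof}

\section{The generalized Tate conjecture for simple fourfolds}\label{sec:simple}

\begin{theorem}\label{thm:simple}
Let $A/L$ be a simple non-CM fourfold which is not in case (a) or (b) of Theorem~\ref{thm:A}. Then $A$ has property (P).
\end{theorem}

We fix a good point and go through the cases of Theorem~\ref{thm:BJ}. Only $Q^3(A)$ and $Q^4(A)$ need attention. By Theorem~\ref{thm:B}, $Q^4(A)=0$ whenever the $p$-rank is at most $2$.

\subsection{Types I and II}
If $A$ is not of Mumford type, apply Lemmas~\ref{lm:sympl} and~\ref{lm:conj}.

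\subsection{Mumford type and type III}
Here $G^{\der}$ is isogenous to $\SL_2^m$, with $m=3$ or $m=2$ respectively, and $V$ is a multiple of the tensor product of the standard representations. Write $[a_1,\dots,a_m]$ for $\Sym^{a_1}\otimes\dots\otimes\Sym^{a_m}$.

At a given place, let $\pm w_i$ be the slopes of the roots of the $i$-th factor, with $w_i\geq0$. A constituent $[a_1,\dots,a_m]$ of $H^n(A)$ has least slope $\frac12(n-\sum a_iw_i)$. The slopes of $V$ are $\frac12(1\pm w_1\pm\dots\pm w_m)$. Comparing with the table in Section~\ref{sec:prelim}, the list of nonzero $w_i$ is one of
\begin{equation}\label{eq:w}
(1),\qquad(\hf),\qquad(\hf,\hf),\qquad(\tfrac13,\tfrac13,\tfrac13).
\end{equation}
In the first case $A$ is ordinary, and in the others its $p$-rank is at most $2$.

For Mumford type we have
$$H^3(A)=\theta V\oplus[3,1,1]\oplus[1,3,1]\oplus[1,1,3].$$
For type III, Lemma~\ref{lm:weil} applies to every copy of $U$ in $V$. So the summands $S_\lambda U$ of $H^\bullet(A)$ for which $\lambda$ has at least three rows lie in the ideal $N^1$. As in Lemma~\ref{lm:sympl}, only the traceless parts of $S_{(2,1)}U$ and $S_{(2,2)}U$ can then contribute to $Q^3(A)$ and $Q^4(A)$. These are $[3,1]\oplus[1,3]$ and $[4,0]\oplus[0,4]$.

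Given a constituent of $Q^3(A)$ or $Q^4(A)$, number the factors so that $a_1\geq3$. By Lemma~\ref{lm:kron}(3), choose a place with $w_1>0$. In every case of \eqref{eq:w} we have $2w_1+\sum w_i>1$. So no constituent of $Q^3(A)$ is effective. If $Q^4(A)\neq0$, then $A$ is ordinary, and hence of type III by hypothesis. In that case $w_1=1$, and $[4,0]$ has slope $0$.

\subsection{Type IV}
By hypothesis $A$ is non-ordinary, so $Q^4(A)=0$ by Theorem~\ref{thm:BJ}(4).

\subsubsection{Imaginary quadratic field}
We have $\bigwedge^2U\otimes U'=\theta U\oplus W$ with $W$ irreducible. Up to conjugacy, the only possible constituents of $Q^3(A)$ are $\bigwedge^3U$ and $W$. If $\bigwedge^4U$ is spanned by a Tate class, then Lemma~\ref{lm:weil} removes $\bigwedge^3U$ and its conjugate, and Lemma~\ref{lm:conj} applies.

Otherwise, by Lemma~\ref{lm:kron}(1), there is a place $v$ at which $\bigwedge^4U$ has slope less than $2$. Its eigenvalue lies in $\End^0(A)$, so $p$ splits in this field. The slopes of $U$ at $v$ are then those of a $p$-divisible group of height four and dimension at most one. They are not all equal, by Lemma~\ref{lm:kron}(3). So they are
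$$\{0^3,1\},\qquad\{0,(\tfrac13)^3\},\qquad\text{or}\qquad\{0^2,(\hf)^2\}.$$
The first two possibilities fall under (a) and (b). In the third, both $\bigwedge^3U$ and $W$ have slope $\hf$ at $v$.

\subsubsection{Quartic CM field}
Each $U_\sigma$ has dimension two. Put $\delta_\sigma=\bigwedge^2U_\sigma$, and let $\Ad_\sigma$ be the three-dimensional constituent of $U_\sigma\otimes U_{\ol\sigma}$. Modulo multiples of divisor classes, $H^3(A)$ is a sum of the irreducible modules
$$\Ad_\sigma\otimes U_\tau\quad\text{and}\quad\delta_\sigma\otimes U_\tau,\qquad\tau\neq\sigma,\ol\sigma.$$
Write the slopes of $U_\sigma$ at $v$ as $\frac12(1+d_\sigma\pm w_\sigma)$, with $w_\sigma\geq0$. Then $d_{\ol\sigma}=-d_\sigma$ and $w_{\ol\sigma}=w_\sigma$. For the two Newton polygons of Theorem~\ref{thm:BJ}(4), the unordered pairs $\{|d_\sigma|,w_\sigma\}$ and $\{|d_\tau|,w_\tau\}$ are
\begin{enumerate}[label=(\roman*)]
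\item both equal to $\{\hf,\hf\}$; or
\item equal to $\{1,0\}$ and $\{0,0\}$, in some order; or
\item both equal to $\{\hf,0\}$.
\end{enumerate}
Which of these holds is independent of $v$, because $\Gal(\ol\bQ/\bQ)$ acts transitively on the places and permutes the $U_\sigma$.

If $\Ad_\sigma\otimes U_\tau$ is effective, then considering $v$ and $\ol v$ gives $2w_\sigma+|d_\tau|+w_\tau\leq1$. In all three cases this fails at a place with $w_\sigma>0$, and such a place exists by Lemma~\ref{lm:kron}(3).

Suppose next that $\delta_\sigma\otimes U_\tau$ is effective. Then at every place
\begin{equation}\label{eq:ineq}
|2d_\sigma+d_\tau|+w_\tau\leq1.
\end{equation}
We show that $\delta_\sigma\otimes U_\tau\subseteq N^1$. This is clear if $\delta_\sigma$ is spanned by divisor classes. Otherwise choose a place with $d_\sigma\neq0$. Case (ii) contradicts \eqref{eq:ineq}. In case (iii), \eqref{eq:ineq} forces $w_\sigma=w_\tau=0$ at this place, and hence at all places, contrary to Lemma~\ref{lm:kron}(3). In case (i), \eqref{eq:ineq} forces $d_\sigma+d_\tau=0$ at every place. So $\bigwedge^4(U_\sigma\oplus U_\tau)$ is spanned by a Tate class, and Lemma~\ref{lm:weil} applies. This proves Theorem~\ref{thm:simple}. \qed

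\section{Threefolds and non-simple fourfolds}\label{sec:nonsimple}

\begin{theorem}\label{thm:nonsimple}
Let $A/L$ have dimension at most four, and suppose that its simple factors have dimension at most three. Then $A$ has property (P).
\end{theorem}

\subsection{Simple threefolds}\label{sub:three}
Let $B$ be a simple non-CM threefold. If $B$ is of type I or II, it has property (P) by Lemmas~\ref{lm:sympl} and~\ref{lm:conj}.

Otherwise $K=\End^0(B)$ is imaginary quadratic and $H^1(B)=U\oplus U'$. Put $\delta=\bigwedge^3U$, and define irreducible modules $\Ad$ and $W$ by
$$U\otimes U'=\Ql\theta\oplus\Ad,\qquad\textstyle\bigwedge^2U\otimes U'=\theta U\oplus W.$$
The eigenvalue of $\delta$ lies in $K$. If $p$ does not split in $K$, then $U$ and $U'$ have the same slopes, and $\delta$ has slope $\frac32$. If $p$ splits, the slopes of $\delta$ are integers, and they are not $0$ or $3$ by Lemma~\ref{lm:kron}(3). So there is a place at which $\delta$ has slope $1$. By the same lemma, the slopes of $U$ at that place are
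\begin{equation}\label{eq:U}
\{0^2,1\}\quad(B\text{ is ordinary})\qquad\text{or}\qquad\{0,(\hf)^2\}\quad(B\text{ has }p\text{-rank one}).
\end{equation}

Let $E_K$ be the reduction of an elliptic curve with complex multiplication by $K$. It is ordinary if $p$ splits in $K$, and supersingular otherwise. In both cases, over a finite extension of $L$, there is a constituent $\chi$ of $H^1(E_K)$ such that $\delta\otimes\chi$ has slope $2$ at every place. Apply Lemmas~\ref{lm:kron}(2) and~\ref{lm:weil} to $U\oplus\chi\subseteq H^1(B\times E_K)$, and restrict to $B$. We get $\delta\subseteq N^1H^3(B)$, and likewise for $\bigwedge^3U'$. Only $W$ and its conjugate can therefore occur in $Q^3(B)$. By Lemma~\ref{lm:conj}, $B$ has property (P).

\subsection{Products}

\begin{proof}[Proof of Theorem~\ref{thm:nonsimple}]
We use induction on $\dim A$. By Section~\ref{sec:slopes} and \S\ref{sub:three}, we may assume that $A$ is non-simple and non-CM, and consider only $n\geq3$. Suppose that $A=A_1\times A_2$ with $\Hom(A_1,A_2)=0$. By Theorem~\ref{thm:BJ}, the tensor product of a constituent of $Q^i(A_1)$ and a constituent of $Q^j(A_2)$ is irreducible. It suffices to show that each such product is not effective, or maps to zero in $Q^{i+j}(A)$. By induction we may assume that $i,j>0$.

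\smallskip
\noindent(1) \textit{$A=E^m\times A'$, where $E$ is a non-CM elliptic curve and $\Hom(E,A')=0$.}
By the proof of Lemma~\ref{lm:sympl}, the constituents of $Q^i(E^m)$ are copies of $\Sym^iH^1(E)$. Since $E$ is ordinary, they have slope $0$ at every place. Hence $\mu(\Sym^iH^1(E)\otimes M)=\mu(M)<1$ for every constituent $M$ of $Q^\bullet(A')$. This argument includes the case $A'=0$.

\smallskip
\noindent(2) \textit{$A=S^2$, where $S$ is a simple non-CM surface.}
Apply Lemmas~\ref{lm:sympl} and~\ref{lm:conj}.

\smallskip
\noindent(3) \textit{$A=S\times A'$, where $S$ is a simple non-CM surface and $\Hom(S,A')=0$.}
The surface $S$ has positive $p$-rank. Let $T$ be a constituent of $Q^2(S)$. By Lemma~\ref{lm:sympl}, its least slope is the same at all places. It is $0$ if $S$ is ordinary, and $\hf$ if $S$ has $p$-rank one. A constituent $M$ of $Q^2(A')$ is not effective, so $\mu(M)=0$ if $A'$ is ordinary, and $\mu(M)=\hf$ if $A'$ has $p$-rank one. There is no such $M$ if $A'$ is supersingular. A constituent $M$ of $H^1(A')$ has $\mu(M)=0$, unless it comes from the supersingular elliptic factors of $A'$, in which case $\mu(M)=\hf$.

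If $T\otimes M$ is effective, then $\mu(T)=\mu(M)=\hf$. Either $M\subseteq H^1(A')$, and $T\otimes M$ comes from $H^3$ of threefolds $S\times E$ of $p$-rank one; or $M\subseteq Q^2(A')$, and $A$ is a fourfold of $p$-rank two. In both cases $T\otimes M$ maps to zero, by Theorem~\ref{thm:B}.

It remains to consider $U\otimes M$, where $U\subseteq H^1(S)$ and $M\subseteq Q^2(A')$. The module $U$ is self-dual, so it has a slope at most $\hf$ at every place. If $A'$ is ordinary, this gives $\mu(U\otimes M)\leq\hf$. If $A'$ has $p$-rank one, then at each place exactly two eigenvalues on $H^2(A')$ have slope $1$, and both are equal to $q$. Take an eigenvalue $\beta\neq q$ of $M$, and a place $v$ at which $U$ has slope $0$. At one of $v$ and $\ol v$, the slope of $\beta$ is $\hf$. So again $\mu(U\otimes M)\leq\hf$.

\smallskip
\noindent(4) \textit{$A=B\times E$, where $B$ is a simple non-CM threefold and $E$ is a CM elliptic curve.}
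We consider $M\otimes\chi$, where $M$ is a constituent of $Q^2(B)$ or $Q^3(B)$, and $\chi$ is a constituent of $H^1(E)$. We know that $\mu(M)<1$. If $B$ is of type IV, we may assume by symmetry that $M$ is $\Ad$, $\bigwedge^2U$ or $W$. Lemma~\ref{lm:weil}, applied to $U\oplus\chi$, gives
\begin{equation}\label{eq:match}
\text{if }\delta\otimes\chi\text{ has slope }2\text{ at all places, then }\textstyle\bigwedge^2U\otimes\chi\text{ and }W\otimes\chi\text{ lie in }N^1.
\end{equation}

Suppose that $E$ is supersingular, so that $\mu(M\otimes\chi)=\mu(M)+\hf$. If $B$ is ordinary, then $\mu(M)=0$. If $B$ has $p$-rank at most one, then $Q^3(A)=Q^4(A)=0$ by Theorem~\ref{thm:B}. If $B$ has $p$-rank two, then $Q^4(A)=0$, so we may assume that $M\subseteq Q^2(B)$. Outside type IV, the constituents of $Q^2(B)$ are conjugate and one of them has slope $0$, so $\mu(M)=0$. In type IV, the prime $p$ does not split in $K$, by \eqref{eq:U}. Then $\mu(\Ad)=0$, and \eqref{eq:match} takes care of $\bigwedge^2U$.

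Suppose that $E$ is ordinary. It suffices to find a place at which $M$ has a slope less than $1$ and $\chi$ has slope $0$. If $M$ is self-dual, take a place $v$ at which $M$ has a slope less than $1$, and replace it by $\ol v$ if necessary. This leaves $M=\bigwedge^2U$ and $M=W$ in type IV. The slopes of $M$ depend only on the restriction of the place to $K$, and the slope of $\chi$ depends only on its restriction to $K'=\End^0(E)$. If $K\neq K'$, the two restrictions can be chosen independently.

If $K=K'$, then $p$ splits in $K$. Choose a place $v$ at which $\delta$ has slope $1$. If $\chi$ has slope $1$ at $v$, then \eqref{eq:match} applies. Otherwise $\chi$ has slope $0$ at $v$. By \eqref{eq:U}, $\bigwedge^2U$ has a slope at most $\hf$ there. By Theorem~\ref{thm:B} and \eqref{eq:U}, $W$ occurs in $Q^3(B)$ only if $B$ is ordinary, and then $W$ has slope $0$ at $v$.

\smallskip
A non-CM simple factor of $A$ has dimension one, two or three, so these four cases cover every possibility.
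\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Property (P) holds by Theorem~\ref{thm:CM} if $A$ is CM, and by Theorems~\ref{thm:simple} and~\ref{thm:nonsimple} otherwise. Now apply Lemma~\ref{lm:P}.
\end{proof}

\end{document}
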